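\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\HHH}{\mathcal H}
\newcommand{\KKK}{\mathcal K}
\newcommand{\JJJ}{\mathcal J}
\newcommand{\PPP}{\mathcal P}
\newcommand{\LL}{\mathbf L}
\newcommand{\UU}{\mathbf U}
\newcommand{\YY}{\mathbf Y}
\newcommand{\tW}{\widetilde W}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Self-similar threshold without symmetry]{The self-similar threshold for blow-up for the supercritical wave equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing wave equation in three space dimensions with a power $p>5$. Radial simulations by Bizo\'n, Chmaj and Tabor indicate that the first excited self-similar solution, which is not explicit, separates blow-up from dispersion. We prove this near that solution, for every $p>5$ and without any symmetry assumption. Modulo the symmetries of the equation, the solution has exactly one unstable mode, and no nonspherical one. Its stable set is a $C^1$ hypersurface. Data on one side blow up, data on the other side scatter, and both regimes obey power laws.
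\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and main results}

Let $p>5$ be a real number. Consider the energy-supercritical equation
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=|u|^{p-1}u,\quad x\in\R^3,\qquad \vec u(0)=(u_0,u_1)\in\HHH,
\end{equation}
where $\vec u=(u,\partial_tu)$ and $\HHH$ is the Banach space of real-valued pairs in $C^5\times C^4$ supported in $\{|x|\le2\}$. We denote by $T_+(u)$ the maximal time of existence. We say that $u$ \emph{scatters} if $T_+(u)=\infty$ and $\vec u$ is asymptotic, as $t\to\infty$, to a free wave in $\dot H^s\times\dot H^{s-1}$ for all $s\in[\frac12,\frac32]$. This range contains the energy space and the scale-invariant space.

Small data scatter, whereas an open set of data leads to blow-up. We are interested in the boundary between the two behaviours. Put $r=|x|$ and
\[
\alpha=\frac2{p-1}\in\Big(0,\frac12\Big),\quad \beta=1-\alpha,\quad b_\infty=(\alpha\beta)^{\frac1{p-1}},\quad u_\infty(r)=b_\infty r^{-\alpha}.
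\]
Then $u_\infty$ is a singular stationary solution. For $U>0$, the function
\[
u_*(t,x)=(1-t)^{-\alpha}U(\rho),\qquad \rho=\frac r{1-t},
\]
solves the equation when
\begin{equation}\label{profile}
(1-\rho^2)U_{\rho\rho}+\Big(\frac2\rho-2(1+\alpha)\rho\Big)U_\rho-\alpha(1+\alpha)U+U^p=0.
\end{equation}
We call \emph{first excited profile} a positive even solution of \eqref{profile}, analytic near $[-1,1]$, such that $U-u_\infty$ has exactly two zeros in $(0,1)$. Its existence was proved in \cite{BMW} for odd $p\ge7$, see also \cite{DD}. Appendix \ref{A:existence} gives a short proof for all $p>5$. We fix such a profile.

Bizo\'n, Chmaj and Tabor \cite{BCT} found numerically, for $p=7$ and radial data, that $u_*$ has one unstable mode and that its stable manifold is the threshold for blow-up. We prove that this picture is correct near $u_*$ and survives when spherical symmetry is dropped.

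Let $\BB$ be the unit ball and $E=H^3(\BB)\times H^2(\BB)$. In the cone $\KKK=\{0\le t<1,\ r\le1-t\}$, we represent $u$ by
\begin{equation}\label{simvar}
\mathbf u(\tau,y)=\big((1-t)^\alpha u,(1-t)^{\alpha+1}\partial_tu\big)(t,(1-t)y),\qquad \tau=-\log(1-t).
\end{equation}
In these variables $u_*$ is an equilibrium $\UU\in E$. Let $\LL$ be the generator of the linearized flow at $\UU$. The three Lorentz boosts give eigenfunctions of $\LL$ with eigenvalue $0$, and the four translations give eigenfunctions with eigenvalue $1$. Our first result is that there is only one more.

\begin{theorem}[Spectrum]\label{T:spec}
The spectrum of $\LL$ in $\{\re\lambda\ge0\}$ is $\{0,1,\lambda_1\}$, where $\lambda_1>1$. These are eigenvalues of algebraic multiplicities $3$, $4$ and $1$. The eigenspace of $\lambda_1$ is spanned by a radial function $\YY$ whose first component is positive on $\overline\BB$.
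\end{theorem}

We next describe all solutions near a truncation of $u_*$.

\begin{theorem}[Threshold]\label{T:threshold}
There exist a smooth pair $(u_0^*,u_1^*)\in\HHH$ equal to $\vec u_*(0)$ near $\overline\BB$, a neighborhood $\mathcal U$ of this pair in $\HHH$, and a $C^1$ function $\eps:\mathcal U\to\R$, vanishing at $(u_0^*,u_1^*)$ and with nowhere vanishing differential, such that the following holds for data in $\mathcal U$.
\begin{enumerate}
\item If $\eps=0$, there is a Poincar\'e transformation $\PPP$, close to the identity, such that $u\circ\PPP$, written in the variables \eqref{simvar}, converges exponentially to $\UU$ in $E$. The solution $u$ is regular outside the future light cone of its singular point $\PPP(1,0)$.
\item If $\eps>0$, then $u$ blows up in finite time.
\item If $\eps<0$, then $u$ is global for positive times, is bounded, and scatters.
\end{enumerate}
\end{theorem}

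Thus the $C^1$ hypersurface $\mathcal M=\{\eps=0\}$ is the common boundary, in $\mathcal U$, of the blow-up set and of the scattering set. The proof also gives the critical exponents.

\begin{theorem}[Scaling laws]\label{T:scaling}
Let $u^\sigma$ be solutions whose data form a $C^1$ curve in $\mathcal U$, with $\eps=0$ and $d\eps/d\sigma>0$ at $\sigma=0$. Then
\[
\sup_{t\ge0,\,x}|u^\sigma(t,x)|\approx|\sigma|^{-\alpha/\lambda_1}\quad(\sigma\to0^-),\qquad
T_+(u^0)-T_+(u^\sigma)\approx\sigma^{1/\lambda_1}\quad(\sigma\to0^+).
\]
\end{theorem}

Here $\approx$ denotes a two-sided bound with positive constants. For $p=7$, the numerical value given in \cite{BCT} is $\lambda_1\simeq11.64$. Our results are local in the data: we do not claim that threshold solutions far from $u_*$ converge to it. We also do not determine the blow-up profile when $\eps>0$.

\subsection{Related works}

The stability without symmetry of the ODE blow-up, which corresponds to constant $U$, is proved in \cite{DS,Os}. Kim \cite{Kim} showed that highly excited solutions of \eqref{profile} are stable with finite codimension under nonradial perturbations, leaving the codimension undetermined. Codimension one stability in a backward light cone is known for two explicit profiles, for the cubic equation in dimension $7$ \cite{GS} and the quadratic equation in dimension $9$ \cite{CGS}. That such solutions lie on a threshold is supported by simulations \cite{GMS} and raised as an open question in \cite{GS,CGS}, see also \cite{KL}. In the energy-critical case the threshold near the ground state is described in \cite{KNS}.

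The model for these questions is Choptuik's critical collapse \cite{Ch}. There, the link between the unstable eigenvalue and the exponent \cite{KHA} and the decay of nonspherical perturbations \cite{MG} were obtained by heuristic and numerical arguments.

Our strategy comes from the work of Duyckaerts and Yang \cite{DY} on radial waves outside a ball. They count unstable modes through the zeros of a symmetry mode, working on nodal intervals. They then use the positivity of the wave flow, in the tradition of John \cite{John}, to follow solutions that leave the stable manifold in the first unstable direction. Their operator is self-adjoint and their argument ends with a soliton resolution theorem. Neither tool is available here.

The hyperbolic coordinates used below appear in \cite{BBMW}. They make the spectral problem self-adjoint for $\re\lambda>\beta$, but eigenvalues with $0\le\re\lambda\le\beta$ are resonances, and excluding them in the nonspherical sectors is the main difficulty. Removing a symmetry mode by a Darboux transformation is a device from proofs of mode stability for explicit profiles, such as \cite{CDGH,DM}. Continuing a solution below $u_\infty$ is familiar for the heat equation \cite{GV}.

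\subsection{Outline of the article}
Section \ref{S:profile} is the core of the paper. It establishes three pointwise inequalities on $U$, corresponding to the angular momenta $\ell=0$, $\ell=1$ and $\ell\ge2$. In Section \ref{S:spec} we deduce Theorem \ref{T:spec}. The hypersurface $\mathcal M$ is constructed in Section \ref{S:manifold}, and its two sides are studied in Section \ref{S:instability}. No step is computer-assisted.

\section{Estimates on the self-similar profile}\label{S:profile}
\subsection{Hyperbolic coordinates}

Write $1-t=e^{-s}\cosh\chi$, $r=e^{-s}\sinh\chi$, and $z=\coth\chi=1/\rho$. In this section and the next, a prime applied to a function of $\chi$ denotes $d/d\chi$, so that $z'=1-z^2$. The functions $\Phi=(\cosh\chi)^{-\alpha}U$ and $v=\rho^\alpha U$ satisfy
\begin{gather}
\Phi''+2z\Phi'+\alpha(2-\alpha)\Phi+\Phi^p=0,\label{eqPhi}\\
(z^2-1)v_{zz}+2\alpha zv_z+v^p-\alpha\beta v=0.\label{eqv}
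\end{gather}
A critical point of $v$ is a strict maximum if $v>b_\infty$ there, and a strict minimum if $v<b_\infty$. Moreover $v\to0$ as $z\to\infty$, the two zeros of $v-b_\infty$ are simple, and $v(1)\neq b_\infty$ by uniqueness of the analytic solution. Hence $v(1)<b_\infty$, $v_z(1)>0$, and $v$ has exactly one critical point $z_1=\coth\chi_1$, a maximum. We call $\{z\ge z_1\}$ the \emph{inner region} and $\{1<z\le z_1\}$ the \emph{outer region}. Put
\[
N=-\frac{\Phi'}{\alpha\Phi},\quad A=\frac{\Phi^{p-1}}\alpha,\quad S=\frac{v^{p-1}}\alpha=\frac A{z^2-1},\quad M=Nz-1,\quad n=\frac{N-1}{z-1}.
\]
Then
\begin{equation}\label{ASN}
A'=-2NA,\qquad S'=2(z-N)S,\qquad N'=2-\alpha+\alpha N^2+A-2Nz.
\end{equation}
So $N\le z$ in the inner region and $N\ge z$ in the outer region, with equality only at $z_1$. The functions $S$ and $n$ are analytic in $z$ at $z=1$, and $n(1)>1$.

Let $Y_\ell$ be a spherical harmonic of degree $\ell$. The function $r^{-1}e^{\mu s}\psi(\chi)Y_\ell$ solves the equation linearized at $u_*$ if and only if
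\begin{equation}\label{mode}
\psi''=(W_\ell+\mu^2)\psi,\qquad W_\ell=\ell(\ell+1)(z^2-1)-(2+\alpha)A.
\end{equation}
In the variables \eqref{simvar} it grows like $e^{\lambda\tau}$ with $\lambda=\mu+\beta$. Time translation, space translations and boosts give respectively the solutions
\begin{equation}\label{symm}
\psi_t=(z-N)\Phi\sinh^2\chi,\qquad \psi_a=M\Phi\sinh^2\chi,\qquad \psi_b=N\Phi\sinh\chi,
\end{equation}
with $(\ell,\mu)=(0,\alpha)$, $(1,\alpha)$ and $(1,-\beta)$.

The function $\psi_a$ is a multiple of $(\cosh\chi)^{-\alpha}\rho U_\rho$, and $U$ is not constant, so $\psi_a\sim C\chi^2$ at $0$ with $C\ne0$. Since $W_1>W_0$ and $\psi_t$ does not vanish on $(0,\chi_1)$, Sturm's theorem shows that $\psi_a$ has no zero in $(0,\chi_1]$. As $M\ge z^2-1$ in the outer region, $M>0$ everywhere. We can thus define a function $c$ by
\begin{equation}\label{defc}
A=(2+c)M-(1+\alpha)(N^2-1).
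\end{equation}
Substituting in \eqref{ASN} and differentiating \eqref{defc}, we obtain
\begin{equation}\label{system}
\begin{gathered}
N'=1-N^2+cM,\qquad M'=-M\big(N+(1-c)z\big),\\
c'=2(z-N)-c\big((1+c)z-(1+2\alpha)N\big).
\end{gathered}
\end{equation}
The logarithmic derivatives $a=\psi_a'/\psi_a$ and $b=\psi_b'/\psi_b$ are therefore
\begin{equation}\label{ab}
a=(1+c)z-(1+\alpha)N,\qquad b=a+\frac{1-c}N=2z-(1+\alpha)N-\frac{(1-c)M}N.
\end{equation}

\begin{lemma}\label{L:basic}
We have $0<c<1$ and $S\le(9-3\alpha)/5<2-\alpha$. In the inner region, $z^2\ge Nz\ge15/4$.
\end{lemma}

\begin{proof}
The Wronskian identity for $\psi_a$ and $\psi_b$ reads
\begin{equation}\label{wronsk}
\frac{1-c}N=\frac{1-2\alpha}{\psi_a\psi_b}\int_0^\chi\psi_a\psi_b.
\end{equation}
Hence $c<1$, and $1-c\sim C\chi^2$ at $0$. At infinity $a\to-\alpha$, so $c\to0$. Let $\varpi>0$ satisfy $\varpi'/\varpi=(1+c)z-(1+2\alpha)N$. Then $\varpi c$ tends to zero at both ends and $(\varpi c)'=2\varpi(z-N)$ is first positive, then negative. Thus $c>0$.

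By \eqref{ab}, $a+b<4z$, so $\psi_a\psi_b/\sinh^4\chi$ decreases. Since $\int_0^\chi\sinh^4\ge\sinh^4\chi/(5z)$, \eqref{wronsk} gives $1-c\ge(1-2\alpha)N/(5z)$. At $z_1$, where $S$ is maximal, $N=z$ and \eqref{defc} gives $S=\beta+c$. The bound on $S$ follows.

The function $v_z$ is annihilated by
\[
\mathcal L=(z^2-1)\partial_z^2+2(1+\alpha)z\partial_z+Q,\qquad Q=(2+\alpha)S+\alpha+\alpha^2\le\tfrac{18}5(1+\alpha).
\]
Let $z_*^2=15/4$ and $\eta=z_*/z-1$. On $[1,z_*]$, using $z^2(z_*-z)\le4z_*^3/27$,
\[
z^3\mathcal L\eta=-2z_*(1+\alpha z^2)+Qz^2(z_*-z)\le0.
\]
If $z_1<z_*$, then $(z^2-1)^{1+\alpha}(\eta v_{zz}-\eta_zv_z)$ is nondecreasing on $[1,z_1]$, zero at $1$ and negative at $z_1$, which is absurd. So $z_1\ge z_*$. Finally $M$ decreases with $\chi$, so $Nz\ge z_1^2$ in the inner region.
\end{proof}

\subsection{A Darboux transformation}

The map $\psi\mapsto\psi'-a\psi$ sends solutions of \eqref{mode} with $\ell=1$ to solutions of
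\begin{equation}\label{darboux}
\phi''=(\tW+\mu^2)\phi,\qquad \tW=W_1-2a'=2a^2-2\alpha^2-W_1.
\end{equation}
By \eqref{defc} and \eqref{ab},
\begin{equation}\label{Omega}
\tW=2c\,\Omega-\alpha A,\qquad \Omega=(2+c)z^2-(1+\alpha)(Nz+1).
\end{equation}
The image of $\psi_b$ is $\phi_b=(1-c)\Phi\sinh\chi$. Define
\[
B=-\frac{c'}{c(1-c)},\qquad R_0=(z-1)(1-\alpha n),\qquad R=\frac{\phi_b'}{\phi_b}-\beta=R_0+cB.
\]
Equations \eqref{darboux} and \eqref{eqPhi} give
\begin{equation}\label{riccati}
R'+2\beta R=\tW-R^2,\qquad R_0'+2\beta R_0=-\alpha A-R_0^2.
\end{equation}
Thus $e^{2\beta\chi}R_0$ decreases. It tends to zero, so $R_0>0$. Subtracting the two equations,
\begin{equation}\label{eqB}
B'=2\Omega-2(z-\alpha N)B+(1-2c)B^2.
\end{equation}
With $\kappa=c/(z-1)$, we also deduce from \eqref{system} that
\begin{gather}
(z+1)n_z=n(n-1)-\kappa(nz+1),\label{eqn}\\
c(1-c)B=\big(2-(1+2\alpha)c\big)(N-z)+cz(c-2\alpha).\label{cB}
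\end{gather}
The equation for $c$ gives $(1+\alpha)\kappa=n-1>0$ at $z=1$. Hence $B\to2$ as $\chi\to\infty$. As $\chi\to0$, $B\sim2z$.

\begin{lemma}\label{L:B}
We have $B>z+1$ everywhere, and $B>\frac{19}{10}z-\frac12N$ in the inner region.
\end{lemma}

\begin{proof}
\emph{Step 1. The first bound.} Let $D=B-z-1$ and $F=\kappa+n\frac{z-\alpha}{2z+1}$. By \eqref{eqB},
\begin{equation}\label{eqD}
D'=2(z-1)(2z+1)(1-F)+\big[(1-2c)(B+z+1)-2(z-\alpha N)\big]D.
\end{equation}
We claim that $F_z<0$ at any point where $D\le0$ and $F=1$.

At such a point $n\ge0$. Otherwise $\kappa>1$, so $z<2$, and $N\ge\min(z,\frac{15}{4z})>1$ by Lemma \ref{L:basic}, a contradiction. Next, $D\le0$ gives $c_z\le\kappa(1-c)$, that is $\kappa_z\le-\kappa^2$. We also have
\begin{multline*}
(z+\alpha)\big(2-(1+2\alpha)c\big)-\big[(1-c)(z+1)-z(c-2\alpha)\big]\\=(1-2\alpha)\big(z-1+c(z+1+\alpha)\big)>0,
\end{multline*}
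so $D\le0$ and \eqref{cB} give $n-1\le\kappa(z+\alpha)$. Combined with $F=1$, this yields
\[
\kappa\ge\frac1{z+\beta}>\frac{1+2\alpha}{2z+1},\qquad n\le\frac{2z+1}{z+\beta}\le\kappa(2z+1).
\]
By \eqref{eqn}, $(z+1)n_z\le\kappa(\alpha n-1)<0$. Therefore
\[
F_z<-\kappa^2+n\frac{1+2\alpha}{(2z+1)^2}\le\kappa\Big(\frac{1+2\alpha}{2z+1}-\kappa\Big)<0,
\]
as claimed.

Now $D>0$ for small $\chi$. Assume that $D$ has a first zero $\chi_0$. Then $F(\chi_0)\ge1$ by \eqref{eqD}. The claim, which says that $F'>0$, and \eqref{eqD} show that $F>1$ and $D<0$ on $(\chi_0,\infty)$. The bracket in \eqref{eqD} tends to $4-2\beta>0$, so $D$ is negative and eventually decreasing. This contradicts $D\to0$.

\emph{Step 2. The second bound.} Let $B_0=\frac{19}{10}z-\frac12N$, so that $B>B_0$ for small $\chi$. At a point of the inner region where $B=B_0$,
\[
(B-B_0)'=2\Omega-2(z-\alpha N)B_0+(1-2c)B_0^2+\tfrac{19}{10}(z^2-1)+\tfrac12(1-N^2+cM).
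\]
At fixed $N$ and $z$, this is affine in $c$ and $\alpha$. Since $B_0\ge\frac75z$, the coefficient $2z^2-2B_0^2+M/2$ of $c$ is negative, and the coefficient $2N(B_0-z)-2\ge\frac45Nz-2$ of $\alpha$ is positive. Replacing $(c,\alpha)$ by $(1,0)$, we get
\[
(B-B_0)'\ge0.49z^2+1.4Nz-0.75N^2-3.9\ge1.14Nz-3.9>0.
\]
So there is no first such point.
\end{proof}

\subsection{The three inequalities}

\begin{proposition}\label{P:three}
For all $\chi>0$,
\[
\text{\rm(i)}\ \ 2N+z>3,\qquad \text{\rm(ii)}\ \ R>0\ \text{ and }\ \tW<R^2,\qquad \text{\rm(iii)}\ \ (2+\alpha)Sn<6.
\]
\end{proposition}

\begin{proof}
Inequality (i) is clear in the outer region, and follows from $N\ge\frac{15}{4z}$ in the inner one. Lemma \ref{L:B} gives $R>0$. We write
\[
k=n-1,\qquad q=\frac{z-1}{z+1},\qquad G=1-\alpha n=\beta-\alpha k>0.
\]

\emph{Step 1. Proof of {\rm(ii)} in the inner region.} By \eqref{Omega} we may assume $\Omega>0$. Then $\tW<(cz+\Omega/(2z))^2$. By Lemma \ref{L:B},
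\[
2\Big(R-cz-\frac\Omega{2z}\Big)>c\Big(\frac45z-N\Big)+\beta(N-2)+\frac{2-\beta}z.
\]
From \eqref{cB} and $B>z$ we get $1-c<c$. The right-hand side is affine in each of the variables $c,\beta\in[\frac12,1]$ and $N\in[\frac{15}{4z},z]$, so it suffices to check the vertices. For $N=z$ the worst case is $c=1$. The resulting values are
\[
\frac{4z}5+\frac1z-2,\quad \frac{3z}{10}+\frac3{2z}-1,\quad \frac{4z}5-\frac3{8z}-1,\quad \frac{2z}5+\frac{23}{8z}-2,\quad \frac{2z}5+\frac3{2z}-1.
\]
The first and third are increasing and positive for $z\ge1.9$. The others are positive by the inequality of arithmetic and geometric means.

\emph{Step 2. Proof of {\rm(ii)} in the outer region.} Here $k\ge0$. Using $R>R_0+c(z+1)$ and \eqref{Omega},
\begin{align*}
R^2-\tW&>R_0^2+\alpha A+2c(N-z)(z-\alpha)+4\alpha c+c^2\big(2-(z-1)^2\big)\\
&\ge(z-1)^2\big(G^2+\alpha S+2ck-c^2\big).
\end{align*}
The last factor is positive if $k\ge c/2$. If $k<c/2$, \eqref{defc} gives
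\[
S=\beta+c+k(1+q)(c/2-\alpha)-(1+\alpha)qk^2\ge\beta+c-\tfrac74k.
\]
Also $G^2\ge\beta^2-k/2$. So the factor is at least $(1-c)(\beta+c)+k(2c-\frac{11}8)$. This is positive if $c\ge\frac{11}{16}$, and otherwise it is at least $\frac12-\frac3{16}c>0$.

\emph{Step 3. Proof of {\rm(iii)}.} In the inner region, $n\le1$ and $(2+\alpha)S<4$. In the outer region, denote $(z+1)\partial_z$ by a dot and let $m=1+qk\ge1$. By \eqref{ASN}, \eqref{defc} and \eqref{eqn},
\[
\dot q=1-q,\qquad \dot S=2kS,\qquad q\dot k=mG-S.
\]
Put $P=-\dot k/S$ and $w=qP=1-mG/S$. Differentiating $w$, we find
\begin{equation}\label{eqP}
q(\dot P-\dot k)=k(1-w)\Big(1+\frac{qn}m\Big)-(1+\alpha)P+w(2-\alpha-2\alpha k+S).
\end{equation}
In particular $P=k/(1+\alpha)<k+2$ at $z=1$. At a point where $P=k+2$, we have $0\le qn\le w<1$, so the first term on the right is at most $k$. Since $S\le2-\alpha$, we have $w\le(1+\alpha k)/(2-\alpha)$, and the last term is at most $(1+\alpha k)(2-\alpha k)\le2+\alpha k$. The right-hand side of \eqref{eqP} is thus at most $-2\alpha$. Hence $P<k+2$ on $[1,z_1]$.

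It follows that $S+\Theta(k)$ is nondecreasing in $z$, where $\Theta(k)=\int_0^k\frac{2y}{y+2}\,dy$. By convexity, $\Theta(k)\ge\Theta(1)+\frac23(k-1)$, and $\Theta(1)=2-4\log\frac32>\frac13$. Since $k(z_1)=0$, we obtain $S+\frac23n\le S(z_1)+1\le\frac{14-3\alpha}5$. Two uses of the inequality of arithmetic and geometric means give
\[
(2+\alpha)Sn\le\frac38\cdot\frac56\cdot\frac{12+6\alpha}5\Big(\frac{14-3\alpha}5\Big)^2\le\frac5{16}\Big(\frac83\Big)^3=\frac{160}{27}<6.\qedhere
\]
\end{proof}

\section{Linearized operator around the self-similar solution}\label{S:spec}
\subsection{Reduction to modes}\label{sub:reduction}

In the variables \eqref{simvar}, the free wave equation defines a strongly continuous semigroup on $E$, of norm $O(e^{-\alpha\tau})$. To see this bound, extend the data to $\R^3$. The free wave is bounded in $H^3\times H^2$, hence in $C^1\times C^0$, for $0\le t\le1$. After rescaling, the second bound controls the derivatives of order at most one, and the first controls the others.

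The operator $\LL$ is the sum of the free generator and of the compact operator $(f_0,f_1)\mapsto(0,pU^{p-1}f_0)$. Compact perturbations do not change the essential growth bound \cite[IV.2.12]{EN}. By the structure theorem for quasi-compact semigroups \cite[V.3.1]{EN}, the spectrum of $\LL$ in $\{\re\lambda\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{\tau\LL}$ decays exponentially on the complementary spectral subspace $E_s$.

The generalized eigenspaces are invariant under rotations, so we can work in one spherical harmonic at a time. Let $\re\lambda\ge0$ and $\mu=\lambda-\beta$, so that $\re\mu>-1$. If $\rho^{-1}\mathsf w(\rho)Y_\ell$ is the first component of an eigenfunction, then $\psi=(\cosh\chi)^{-\mu}\mathsf w$ solves \eqref{mode}.

The equation for $\mathsf w$ has Frobenius exponents $0$ and $-\mu$ at $\rho=1$. Its solutions that are $C^1$ at this point are therefore the multiples of a single analytic solution $\mathsf w_\mu$, normalized by $\mathsf w_\mu(1)=1$, which depends analytically on $\mu$. We call the corresponding function $\psi=\psi_\mu$ a \emph{mode} if it vanishes at $\chi=0$, in which case it is $O(\chi^{\ell+1})$. Since $H^3\subset C^1$, eigenfunctions correspond exactly to modes.

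The function $e^{\mu\chi}\psi$ is analytic in $e^{-2\chi}$ and has a nonzero limit at infinity. Thus $h=\psi'+\mu\psi$ satisfies
\begin{equation}\label{eqh}
h'=\mu h+W_\ell\psi,\qquad h=O\big(e^{-(\re\mu+2)\chi}\big)\quad\text{as }\chi\to\infty.
\end{equation}
For a mode, we define $I=2\re\int_0^\infty\bar\psi h\,d\chi$.

\begin{lemma}\label{L:I}
If $\re\mu\ge0$, then $I>0$. If $I\ne0$, then $\mu$ is real and the mode is not part of a nontrivial Jordan chain. If $\ell=0$ and $\mu$ is real, then $\psi'(0)\,\partial_\mu\psi_\mu(0)=I$.
\end{lemma}

\begin{proof}
The first point follows from $2\re\bar\psi h=(|\psi|^2)'+2\re\mu\,|\psi|^2$. Integrating the identity $(\im\bar\psi h)'=2\im\mu\,\re\bar\psi h$ gives $I\im\mu=0$.

Let $\mu$ be real. A Jordan chain gives a function $\psi_1=(\cosh\chi)^{-\mu}(\mathsf w_1-\mathsf w\log\cosh\chi)$, with $\mathsf w_1\in C^1([0,1])$, such that
\[
\psi_1''=(W_\ell+\mu^2)\psi_1+2\mu\psi,\qquad \psi_1(0)=0.
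\]
When $\ell=0$, the function $\partial_\mu\psi_\mu$ has the same form and solves the same differential equation. In both cases $h_1=\psi_1'+\mu\psi_1+\psi$ is $O(\chi e^{-(\mu+2)\chi})$ at infinity, and $(\psi h_1-h\psi_1)'=2\psi h$. Hence $\psi'(0)\psi_1(0)=I$, which proves both remaining assertions.
\end{proof}

\subsection{The radial sector}

Let $\ell=0$ and $V=-W_0=(2+\alpha)A$. We first show that $I>0$ for every mode. By Lemma \ref{L:I} we can assume $\re\mu=-\sigma\in(-1,0)$. By \eqref{eqh},
\begin{equation}\label{twoid}
\big(e^{-2\sigma\chi}|\psi|^2\big)'=2e^{-2\sigma\chi}\re\bar\psi h,\qquad
\big(e^{2\sigma\chi}|h|^2\big)'=2e^{2\sigma\chi}W_\ell\re\bar\psi h.
\end{equation}
Let $\theta=e^{-2\sigma\chi}(1-e^{-2\sigma\chi})/V$. Then
\[
2\re\bar\psi h=\big(e^{-2\sigma\chi}|\psi|^2-\theta e^{2\sigma\chi}|h|^2\big)'+\theta'e^{2\sigma\chi}|h|^2.
\]
The function $\sigma-\sigma/(e^{2\sigma\chi}-1)$ increases with $\sigma$. So, by Proposition \ref{P:three}\,(i),
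\[
\frac{\theta'}\theta=2N-2\sigma+\frac{2\sigma}{e^{2\sigma\chi}-1}\ge2N+z-3>0.
\]
Since $|h|^2/V\to0$ at infinity, $I\ge\lim e^{-2\sigma\chi}|\psi|^2>0$. All radial eigenvalues with $\re\lambda\ge0$ are thus real and simple.

For real $\mu\ge-\beta$, let $\nu(\mu)$ be the number of zeros of $\mathsf w_\mu$ in $[0,1)$. These zeros are simple and $\mathsf w_\mu(1)=1$, so $\nu$ can only change at a mode. By Lemma \ref{L:I} and $I>0$, at each mode one zero leaves $[0,1)$ through $0$ as $\mu$ increases. Also $\nu=0$ for $\mu>\sqrt{\sup V}$. Hence $\nu(\mu)$ is the number of modes in $[\mu,\infty)$. The solution $\psi_t$ shows that $\alpha$ is a mode and that $\nu(\alpha)=2$.

It remains to prove $\nu(-\beta)\le2$. Put $z=\cosh\vartheta$ and $\varpi=(\sinh\vartheta)^{2\alpha-1}$. The function $y=z^\beta\mathsf w_{-\beta}(1/z)$ solves the linearization of \eqref{eqv}. Differentiating \eqref{eqv} in $\vartheta$, we get, with $\eta=v_\vartheta$,
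\[
\big(\varpi(\eta y_\vartheta-y\eta_\vartheta)\big)_\vartheta=(1-2\alpha)\frac{\varpi\,\eta\,y}{\sinh^2\vartheta}.
\]
Integrating between consecutive zeros of $y$ gives a contradiction if $\eta$ does not vanish between them. The same holds when the second zero is the one at $\rho=0$, because then $y$, $\eta$ and their derivatives are $O(e^{-\alpha\vartheta})$ and the boundary term vanishes. So $\mathsf w_{-\beta}$ has at most one zero in each of $[0,1/z_1]$ and $[1/z_1,1)$.

There are therefore exactly two radial modes, $\alpha$ and some $\mu_1>\alpha$. We set $\lambda_1=\mu_1+\beta>1$. Since $\nu(\mu_1)=1$, the function $\mathsf w_{\mu_1}/\rho$ is positive on $[0,1]$.

\subsection{The sector $\ell=1$}

Let $\psi$ be a mode and $\phi=\psi'-a\psi$. If $\phi=0$, then $\psi$ is a multiple of $\psi_a$ and $\lambda=1$. Assume $\phi\ne0$, and put $\tilde h=\phi'+\mu\phi$. We have $\phi=O(\chi^3)$ and $R\sim3/\chi$ at $0$. At infinity, $e^{\mu\chi}\phi$ is analytic in $e^{-2\chi}$, and $R\approx e^{-2\chi}$. So $|\tilde h|^2/R-R|\phi|^2$ tends to zero at both ends. By \eqref{darboux} and \eqref{riccati},
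\[
\Big(\frac{|\tilde h|^2}R-R|\phi|^2\Big)'=2\re\lambda\,\Big(\frac{|\tilde h|^2}R+R|\phi|^2\Big)+(R^2-\tW)\Big|\frac{\tilde h}R-\phi\Big|^2.
\]
By Proposition \ref{P:three}\,(ii), $\tilde h=R\phi$. Inserting this in \eqref{darboux} gives $R'=2\mu R+\tW-R^2$. By \eqref{riccati}, $\mu=-\beta$. Thus $\lambda=0$ and $\psi$ is a multiple of $\psi_b$.

Lemma \ref{L:I} excludes a Jordan chain at $\lambda=1$. For $\psi=\psi_b$ and $\phi=\phi_b$, we have $\phi'=(1-2\alpha)\psi-a\phi$, and thus
\[
\big((h-a\psi)^2-\alpha^2\psi^2\big)'=2R\phi^2+2(1-2\alpha)\psi h.
\]
The function differentiated on the left vanishes at $0$, and it is $O(e^{-2\alpha\chi})$ at infinity because $a+\alpha=O(e^{-2\chi})$. Hence $I<0$, and there is no Jordan chain at $\lambda=0$ either.

\subsection{The sectors $\ell\ge2$}

Since $(2+\alpha)S<4$, we have $W_\ell\approx z^2-1>0$. By Proposition \ref{P:three}\,(iii),
\[
\big(e^{2\chi}W_\ell\big)'=-2e^{2\chi}(z-1)(z^2-1)\big(\ell(\ell+1)-(2+\alpha)Sn\big)<0.
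\]
Let $\psi$ be a mode. If $\re\mu=-\sigma\in(-1,0)$, the second identity in \eqref{twoid} and an integration by parts give
\[
I=-\int_0^\infty e^{2\sigma\chi}|h|^2\Big(\frac1{e^{2\sigma\chi}W_\ell}\Big)'d\chi<0.
\]
So $\mu$ is real in all cases, by Lemma \ref{L:I}. Let $\chi_0\ge0$ be the largest zero of $\psi$. On $(\chi_0,\infty)$ we have $\psi>0$, so $e^{-\mu\chi}h$ increases to $0$ by \eqref{eqh}. Then $h<0$ and $e^{\mu\chi}\psi$ decreases, which is incompatible with $\psi(\chi_0)=0$. There is no mode in these sectors, and Theorem \ref{T:spec} is proved.\qed

\section{Construction of the stable manifold}\label{S:manifold}
\subsection{The Cauchy problem and the truncated data}

Let $S_L$ be the free wave flow. Solutions satisfy
\[
u=S_L(u_0,u_1)+\JJJ(|u|^{p-1}u),\qquad \JJJ F(t,x)=\int_{|y|<t}\frac{F(t-|y|,x-y)}{4\pi|y|}\,dy.
\]
We recall the classical theory of this equation, see \cite{John}. In any closed backward light cone there is a unique local continuous solution, which can be continued as long as it stays bounded. It is $C^j$ for data in $C^{j+1}\times C^j$, $j\le5$, since the nonlinearity is $C^5$. The \emph{domain} of $u$ is the union of the closed cones on which it exists. For a small $t_*>0$, the solution map is $C^1$ from a neighborhood of a given pair in $\HHH$ to $C^4([-t_*,t_*]\times\R^3)$.

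To radial data we associate $g=\partial_r(ru_0)+ru_1$. Then
\begin{equation}\label{radial}
r\,S_L(u_0,u_1)(t,r)=(r-t)_+\,u_0(r-t)+\frac12\int_{|r-t|}^{r+t}g.
\end{equation}
As in \cite{DY}, the signs of $u_0$ and $g$ thus control the sign of the free wave.

Assume that $w=(1-t)^{-\mu}\mathsf w(\rho)$ is smooth and solves $w_{tt}-w_{rr}=(1-t)^{-2}\mathsf q(\rho)w$, with $\mu>-1$. The function $g$ associated with $w/r$ at $t=0$ satisfies $(1-\rho)g_\rho=(\mu+1)g-\mathsf q\mathsf w$, so
\[
g(\rho)=(1-\rho)^{-\mu-1}\int_\rho^1(1-y)^\mu\,\mathsf q(y)\mathsf w(y)\,dy.
\]
This applies to $\UU$, with $\mu=-\beta$ and $\mathsf q=U^{p-1}$, and to $\YY$, with $\mu=\mu_1$ and $\mathsf q=pU^{p-1}$. In both cases $g>0$ on $[0,1]$. By \eqref{radial}, there is $c_0>0$ such that
\begin{equation}\label{positive}
S_L\UU\ge c_0\quad\text{and}\quad S_L\YY\ge c_0\quad\text{in }\KKK.
\end{equation}
For $\UU$, we have moreover $U(1)<b_\infty$ and $g(1)=U(1)^p/\alpha<\beta b_\infty$. Let $0\le\zeta\le1$ be a smooth radial cutoff, equal to $1$ near $\overline\BB$ and supported close enough to it. Define
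\[
(u_0^*,u_1^*)=\big(\zeta U,\ \zeta\,\partial_tu_*(0)-\zeta_rU\big).
\]
The associated function is $g^*=\zeta g$. So $u_0^*\ge0$, $g^*\ge0$, and for some $\theta_0<1$,
\begin{equation}\label{tail}
u_0^*\le\theta_0u_\infty\quad\text{and}\quad g^*\le\theta_0\beta u_\infty\qquad\text{for }r\ge1.
\end{equation}

\subsection{The function $\eps$}

Normalize $\|\YY\|_E=1$. By Theorem \ref{T:spec},
\[
E=E_s\oplus E_{\rm sym}\oplus\R\YY,
\]
where $E_{\rm sym}$ is spanned by the seven symmetry modes. Let $\Pi$ be the projection on $E_s$. For some $\omega>0$ and all $\tau\ge0$,
\[
\|e^{\tau\LL}\Pi\|\lesssim e^{-2\omega\tau},\qquad \|e^{-\tau\LL}(1-\Pi)\|\lesssim1,\qquad \|e^{\tau\LL}\|\lesssim e^{\lambda_1\tau}.
\]
In $\KKK$, the difference $\mathbf f=\mathbf u-\UU$ solves $\partial_\tau\mathbf f=\LL\mathbf f+\mathbf N(\mathbf f)$. The map $\mathbf N$ is smooth near $0$ in $E$, since $U>0$, and it vanishes to second order at $0$. For $\xi\in E_s$, consider the Lyapunov--Perron equation
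\[
\mathbf f(\tau)=e^{\tau\LL}\xi+\int_0^\tau e^{(\tau-\tau')\LL}\Pi\mathbf N(\mathbf f(\tau'))\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\LL}(1-\Pi)\mathbf N(\mathbf f(\tau'))\,d\tau'.
\]
We apply the implicit function theorem in the norm $\sup_\tau e^{\omega\tau}\|\mathbf f(\tau)\|_E$. For small $\xi$ it gives a solution $\mathbf f_\xi$, which is $C^1$ in $\xi$, with
\[
\|\mathbf f_\xi(\tau)\|_E\lesssim\|\xi\|_Ee^{-\omega\tau},\qquad \mathbf f_\xi(0)=\xi+O(\|\xi\|_E^2).
\]

For small $\gamma\in\R^7$, let $\PPP_\gamma$ be a boost centered at $(1,0)$ followed by a space-time translation. For data near $(u_0^*,u_1^*)$, let $\Psi(u_0,u_1,\gamma)\in E$ be the Cauchy data of $u\circ\PPP_\gamma$ on $\{0\}\times\BB$, minus $\UU$. Since $u\in C^4$ near $t=0$, the map $\Psi$ is $C^1$ with values in $C^3\times C^2\subset E$. It vanishes at $(u_0^*,u_1^*,0)$, where $\partial_\gamma\Psi$ is an isomorphism onto $E_{\rm sym}$. By the implicit function theorem, the equation
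\begin{equation}\label{decomp}
\Psi(u_0,u_1,\gamma)=\mathbf f_\xi(0)+\eps\YY
\end{equation}
defines $(\gamma,\xi,\eps)$ as $C^1$ functions of the data in a neighborhood $\mathcal U$ of $(u_0^*,u_1^*)$. At this pair, the derivative of $\eps$ in the direction of a smooth extension of $\YY$ is $1$. Shrinking $\mathcal U$, the differential of $\eps$ does not vanish on it.

From now on $\PPP=\PPP_\gamma$ and $\tilde u=u\circ\PPP$. The data of $\tilde u$ are supported in $\{r\le3\}$ and are close to $(u_0^*,u_1^*)$ in $C^1\times C^0$. By uniqueness, $\PPP$ maps the domain of $\tilde u$ onto that of $u$, apart from a layer near the initial surface where both solutions are bounded. Let $T$ be the time coordinate of $\PPP(1,0)$. It is a $C^1$ function on $\mathcal U$.

\subsection{Leaving the stable manifold}

Let $\delta>0$ be small. Take $\mathcal U$ so small that $|\eps|\le\delta e^{-\lambda_1}$ and $\|\mathbf f_\xi(\tau)\|_E\le\delta^2e^{-\omega\tau}$. Define $\tau_1\in[1,\infty]$ by $|\eps|e^{\lambda_1\tau_1}=\delta$, and let $\mathbf f$ be the perturbation associated with $\tilde u$. As long as $\tau\le\tau_1$ and $\|\mathbf f-\mathbf f_\xi\|_E\le2|\eps|e^{\lambda_1\tau}$, \eqref{decomp} and Duhamel's formula give
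\begin{align*}
\|\mathbf f-\mathbf f_\xi-\eps e^{\lambda_1\tau}\YY\|_E
&\lesssim\int_0^\tau e^{\lambda_1(\tau-\tau')}\big(\delta^2e^{-\omega\tau'}+|\eps|e^{\lambda_1\tau'}\big)|\eps|e^{\lambda_1\tau'}d\tau'\\
&\lesssim\delta|\eps|e^{\lambda_1\tau}.
\end{align*}
By continuity, $\mathbf f$ exists up to $\tau_1$, and
\begin{equation}\label{eject}
\sup_{\tau\le\tau_1}\|\mathbf f(\tau)\|_E\le3\delta,\qquad \mathbf f(\tau_1)=\operatorname{sign}(\eps)\,\delta\YY+O_E(\delta^2)\quad\text{if }\eps\neq0.
\end{equation}

\section{Instability}\label{S:instability}
\subsection{Positivity and the exterior of the cone}

The operator $\JJJ$ is positive and the nonlinearity is increasing. This gives the \emph{comparison principle}: if the free evolutions of the data of two solutions are ordered in a backward cone, then so are the solutions, as long as both exist. Indeed, the negative part $F$ of their difference satisfies $F\le C\JJJ F$ on compact subcones, so it vanishes by Gronwall's lemma.

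For $\eta>0$, let $Z_\eta=b_\infty(\eta^2+r^2)^{-\alpha/2}$. A direct computation gives
\begin{equation}\label{Z}
-\Delta Z_\eta\ge Z_\eta^p,\qquad \beta Z_\eta\le\partial_r(rZ_\eta)\le Z_\eta.
\end{equation}
The next lemma propagates a bound from $\KKK$ to the rest of space-time. Nonradial solutions are handled by comparison with a radial majorant.

\begin{lemma}\label{L:exterior}
There are $\delta_0,c_1>0$ with the following property. Let $u$ be a solution with data supported in $\{r\le3\}$ and $\delta_0$-close to $(u_0^*,u_1^*)$ in $C^1\times C^0$. Let $\Gamma$ be a closed backward cone and $K\ge1$. Assume that $u$ exists on $\Gamma\cap\KKK$ and satisfies there
\[
|u|\le\mathfrak u:=\min\big((1+\delta_0)u_*,K\big).
\]
Then $u$ exists on $\Gamma$, and $|u|\le Z_\eta$ on $\Gamma\setminus\KKK$, where $\eta=c_1K^{-1/\alpha}$.
\end{lemma}

\begin{proof}
By Kirchhoff's formula, $|S_L(u_0-u_0^*,u_1-u_1^*)|\lesssim\delta_0(1+t+r)^{-1}$. By \eqref{radial} and \eqref{Z}, $S_L(u_0^*,u_1^*)\ge0$ and $S_L(Z_1,0)\ge\beta Z_1(t+r)$. Hence
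\[
|S_L(u_0,u_1)|\le\bar u_L:=S_L(u_0^*+C\delta_0Z_1,u_1^*).
\]
Consider the radial function $\bar u=\bar u_L+\JJJ(\mathbf 1_\KKK\mathfrak u^p+\mathbf 1_{\KKK^c}Z_\eta^p)$. On $\{t+r=1\}$, only the source in $\KKK$ contributes. There $u_*=S_L\UU+\JJJ u_*^p$, with both terms nonnegative. For $\delta_0$ small and some $\theta_1\in(\theta_0,1)$, we deduce
\[
\bar u\le(1+C\delta_0)u_*\le\theta_1u_\infty\quad\text{on }\{t+r=1\}.
\]
Since $\mathfrak u^p\lesssim(1+K^{-1/\alpha}-t)^{-\alpha-2}$, we also have $\bar u\le CK$ on this set. If $c_1$ is small, then $Z_\eta\ge\min(\theta_1u_\infty,CK)$ everywhere, and $Z_\eta\ge\theta_1u_\infty$ for $r\ge1$.

Let $w=r(Z_\eta-\bar u)$. We have shown that $w\ge0$ on $\{t+r=1\}$. By \eqref{tail} and \eqref{Z}, $w\ge0$ and $(\partial_t+\partial_r)w\ge0$ on $\{t=0,\ r\ge1\}$. Moreover $w=0$ on $\{r=0\}$, and $(\partial_t-\partial_r)(\partial_t+\partial_r)w\ge0$ in $\{t+r>1\}$. Integrating along incoming rays, then along outgoing rays, we obtain $w\ge0$ in $\{t+r\ge1\}$.

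On the part of $\Gamma\setminus\KKK$ where $u$ exists, we thus have
\[
|u|\le\bar u_L+\JJJ|u|^p\le Z_\eta+\JJJ\big(\mathbf 1_{\KKK^c}(|u|^p-Z_\eta^p)\big).
\]
Gronwall's lemma for $\mathbf 1_{\KKK^c}(|u|-Z_\eta)_+$ gives $|u|\le Z_\eta$. So $u$ stays bounded and exists on all of $\Gamma$.
\end{proof}

\subsection{Proof of Theorems \ref{T:threshold} and \ref{T:scaling}}

Put $d=e^{-\tau_1}=(|\eps|/\delta)^{1/\lambda_1}$ and $t_1=1-d$. If $\delta$ is small, \eqref{eject} gives
\begin{equation}\label{before}
\tfrac12u_*\le\tilde u\le(1+\delta_0)u_*\quad\text{in }\KKK\cap\{t\le t_1\}.
\end{equation}

\emph{Case 1: $\eps=0$.} Then $\mathbf f=\mathbf f_\xi$ decays exponentially, so $\tilde u$ is singular at $(1,0)$. Lemma \ref{L:exterior} applies to every closed backward cone that does not contain this point. This proves (1), and shows that $T_+(u)=T$.

\smallskip
Assume now $\eps\neq0$, and let $\hat u(t,x)=d^\alpha\tilde u(t_1+dt,dx)$. Its data on $\BB$ are $\UU\pm\delta\YY+O_E(\delta^2)$, where $\pm$ is the sign of $\eps$. For small $j\in\R$, the data of $u_*(\cdot+j,\cdot)$ are $\UU+O(|j|)$ in $C^1\times C^0$. By Kirchhoff's formula, the free evolution of data in $C^1\times C^0(\overline\BB)$ is bounded in $\KKK$ by a multiple of their norm. By \eqref{positive}, we can therefore fix $\delta$ small, then $j>0$ small compared with $\delta$, so that in $\KKK$
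\begin{align*}
S_L\vec{\hat u}(0)&\ge S_L\vec u_*(j)&&\text{if }\eps>0,\\
0\le S_L\vec{\hat u}(0)&\le\min\big(S_L\vec u_*(0),S_L\vec u_*(-j)\big)&&\text{if }\eps<0.
\end{align*}

\emph{Case 2: $\eps>0$.} By the comparison principle, $\hat u\ge u_*(\cdot+j,\cdot)$ in the backward cone of $(1-j,0)$, as long as $\hat u$ exists. So $(1-jd,0)$ is not in the domain of $\tilde u$, which proves (2). On the other hand, by \eqref{before} and Lemma \ref{L:exterior}, $\tilde u$ exists on every closed backward cone that does not meet $\KKK\cap\{t>t_1\}$. Since $\PPP$ is close to the identity,
\begin{equation}\label{lifespan}
jd\le T-T_+(u)\le2d.
\end{equation}

\emph{Case 3: $\eps<0$.} The comparison principle gives $0\le\hat u\le\min(u_*,u_*(\cdot-j,\cdot))$, and in particular $\hat u$ exists in $\KKK$. With \eqref{before}, we get $|\tilde u|\le\min((1+\delta_0)u_*,Cd^{-\alpha})$ in $\KKK$. By Lemma \ref{L:exterior}, $\tilde u$ is global and $|\tilde u|\le Z_\eta$ outside $\KKK$, with $\eta\approx d$. As $\tilde u(t_1,0)\gtrsim d^{-\alpha}$, the solution $u$ is global and
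\begin{equation}\label{amplitude}
\sup_{t\ge0,\,x}|u(t,x)|\approx d^{-\alpha}.
\end{equation}

Scattering follows from a smoothing argument of Kato type. For $t\ge1$ we have $|\tilde u|^{p-1}\le\alpha\beta r^{-2}$. Fix $t'>1$ and let $\mathfrak n(x)=\|\tilde u(\cdot,x)\|_{L^2(1,t')}$, a bounded function with compact support. By the strong Huygens principle, the free wave with the same data as $\tilde u$ at $t=1$ has $L^2_t$ norm $O((1+r)^{-1})$. Minkowski's inequality in Duhamel's formula gives
\[
\mathfrak n\le C(1+r)^{-1}+\alpha\beta\,(-\Delta)^{-1}(r^{-2}\mathfrak n),
\]
with $C$ independent of $t'$. By Hardy's inequality, $r^{-1}(-\Delta)^{-1}r^{-1}$ has norm at most $4$ on $L^2(\R^3)$. Since $4\alpha\beta<1$, the norm $\|\mathfrak n/r\|_{L^2}$ is bounded independently of $t'$.

Now $|\tilde u|^{2(p-1)}\lesssim\tilde u^2/r^2$ for $t\ge1$. Hence $|\tilde u|^{p-1}$, and so $|u|^{p-1}$, belongs to $L^2([0,\infty)\times\R^3)$. Recall the Strichartz estimate
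\[
\|w\|_{L^4_{t,x}}+\sup_t\|\vec w(t)\|_{\dot H^{1/2}\times\dot H^{-1/2}}\lesssim\|\vec w(0)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|(\partial_t^2-\Delta)w\|_{L^{4/3}_{t,x}}.
\]
Apply it to $u$ and $\nabla u$ on a half-line of times where $|u|^{p-1}$ is small in $L^2_{t,x}$. It shows that $u,\nabla u\in L^4_{t,x}$, so that the nonlinearity and its gradient are in $L^{4/3}_{t,x}$. This gives scattering for $s=\frac12$ and $s=\frac32$, and for intermediate $s$ by interpolation. Theorem \ref{T:threshold} is proved.

\smallskip
Along the curve of Theorem \ref{T:scaling}, $d\approx|\sigma|^{1/\lambda_1}$. Moreover $T=T_+(u^0)+O(|\sigma|)$, and $|\sigma|=o(d)$ because $\lambda_1>1$. The two laws follow from \eqref{amplitude} and \eqref{lifespan}.\qed

\appendix
\section{Existence of the first excited profile}\label{A:existence}

We use a shooting argument, as in \cite{BMW,DD}. Let $F(v)=|v|^{p-1}v-\alpha\beta v$. For $b\in(0,b_\infty)$, equation \eqref{eqv} has a unique solution analytic at $z=1$ with $v(1)=b$, and it depends smoothly on $b$. This is proved in \cite[Section 2]{BMW}, using only the analyticity of the nonlinearity near $b$. With $z=\cosh\vartheta$,
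\[
v_{\vartheta\vartheta}-(1-2\alpha)\coth\vartheta\;v_\vartheta+F(v)=0.
\]
The energy $H=\frac12v_\vartheta^2+\int_0^vF$ satisfies $H_\vartheta=(1-2\alpha)\coth\vartheta\;v_\vartheta^2$. So $v$ is global and $H$ increases.

If $v$ is eventually monotone and bounded, it tends to a zero of $F$ and $v_\vartheta\to0$. This zero is not $b_\infty$, where the energy is minimal. Sturm's theorem excludes $v\to\infty$. Hence $v$, which initially increases, has a first critical point, a maximum above $b_\infty$. After this point, exactly one of the following occurs:
\begin{enumerate}
\item[(a)] $v$ decreases until it vanishes;
\item[(b)] $v$ has a second critical point while still positive;
\item[(c)] $v$ decreases to $0$ as $\vartheta\to\infty$.
\end{enumerate}
Zeros and critical points are nondegenerate, so (a) and (b) are open conditions on $b$.

The linearization at $b_\infty$ is oscillatory, since $4F'(b_\infty)=8\beta>(1-2\alpha)^2$. So (b) holds for $b$ close to $b_\infty$. If $b$ is small, then $H\ge-Cb^2$. While $v$ increases from $b_\infty/2$ to $b_\infty$, the derivative $dH/dv\ge(1-2\alpha)v_\vartheta$ is bounded below independently of $b$. Thus $H$ becomes positive, which excludes (b) and (c). By connectedness, (c) occurs for some $b$.

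For this $b$, the function $v-b_\infty$ has exactly two zeros. The characteristic exponents of the equation at $v=0$, $\vartheta=\infty$ are $\beta$ and $-\alpha$. Standard asymptotic integration gives $v\sim Ce^{-\alpha\vartheta}$ with $C>0$, and $v_\vartheta\sim-\alpha v$. Therefore $U=z^\alpha v$ has a finite positive limit at $\rho=0$, and $\rho U_\rho\to0$. Integrating
\[
\big(\rho^2(1-\rho^2)^\alpha U_\rho\big)_\rho=\rho^2(1-\rho^2)^{\alpha-1}\big(\alpha(1+\alpha)U-U^p\big)
\]
from $0$ shows that $U$ is the even analytic solution of \eqref{profile} with this limit. It is a first excited profile.

\end{document}
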